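\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{a4,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Pst}{\mathcal{P}_{\mathrm{st}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}

\title{Existence of Quantum Curves via $x$-$y$ Duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

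\begin{document}

\begin{abstract}
We determine when generalized topological recursion has a quantum curve. For a spectral curve of any genus in $\C^2$, $\C\times\C^*$ or $(\C^*)^2$, and for any base point, the non-perturbative wave function has a quantum curve if and only if the key points satisfy an explicit local condition. In $\C^2$ the condition is empty, and in $(\C^*)^2$ it singles out logarithmic topological recursion. For curves that are smooth in their toric compactification, we find a value of the theta parameter at which the quantum curve has the same Newton polygon and the same classical equation as the spectral curve. This extends the canonical quantum curves of Guo and Zhang from genus one to all genera.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Topological recursion (TR) \cite{CEO,EO} assigns a system of symmetric differentials to a Riemann surface with two functions $x$ and $y$. The integrals of these differentials assemble into a wave function. This function is expected to be annihilated by a quantization of the equation between $x$ and $y$, called a quantum curve \cite{GS}.

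The study of the $x$-$y$ duality has produced logarithmic TR (Log-TR) \cite{ABDKS-Log} and generalized TR (Gen-TR) \cite{ABDKS-Gen}. The latter accepts arbitrary meromorphic differentials $dx$ and $dy$, together with a choice of so-called key points. Hock and Shadrin \cite{HS}, extending work of Weller \cite{Wel}, computed how the duality transforms quantum curves with arbitrary base points. Their formula gives a quantum curve whenever one is known on the dual side. They ask whether Gen-TR has a quantum curve in general, and they propose Log-TR as the right tool for curves in exponential variables.

The starting point of this paper is that the duality can be used at one point at a time, with no explicit knowledge of either side. At a key point the wave function has poles of unbounded order, but its formal Laplace transform is holomorphic. We therefore measure poles after the Laplace transform at the key points, and before it at all other points. Under a local condition, the quantized coordinates raise these pole orders by bounded amounts, and the Riemann--Roch theorem forces an equation. This gives the following results, all in arbitrary genus.

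\begin{itemize}
\item We give a necessary and sufficient condition for the existence of a quantum curve (Theorem~\ref{thm:main}). It always holds when $x$ and $y$ are meromorphic. When $e^x$ and $e^y$ are meromorphic, it holds exactly for immersed curves with the key points of Log-TR.
\item For immersed curves with the standard key points, the operator has the smallest possible order and explicitly bounded degree (Proposition~\ref{prop:order}).
\item For smooth curves, the apparent singularities disappear at a distinguished value of the theta parameter (Theorem~\ref{thm:can}). Under a transversality and a framing assumption, the operator is the Weyl quantization of the curve with only its $\fg$ moduli corrected, where $\fg$ is the genus. Every such operator arises in this way, including the uncorrected one.
\end{itemize}

\subsection{Organization of the paper}
Section~\ref{sec:back} fixes the setting, reviews earlier results, and states the duality theorem on which the proofs rest. Section~\ref{sec:main} contains the main results and their proofs. Section~\ref{sec:ex} gives examples.

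\section{Background}\label{sec:back}

\subsection{Generalized topological recursion}
Let $\Sigma$ be a compact connected Riemann surface of genus $\fg$ with a symplectic basis of cycles $\fA_j,\fB_j$. Let $v=(v_1,\dots,v_\fg)$ be the normalized holomorphic differentials, $\tau$ the period matrix, $B$ the normalized bidifferential, and $\cE$ the prime form \cite{Fay}. Let $dx$ and $dy$ be non-zero meromorphic differentials. For $q\in\Sigma$ put
\[
r_q=1+\ord_q dx,\qquad s_q=1+\ord_q dy .
\]
The point $q$ is \emph{special} unless $r_q=s_q=1$ or $r_q+s_q\le0$.

Gen-TR \cite{ABDKS-Gen} takes as further input any set $\cP$ of special points, the \emph{key points}. It produces symmetric differentials $\omega_{g,n}$ with $\omega_{0,1}=y\,dx$ and $\omega_{0,2}=B$. For $2g-2+n>0$ they have, in each variable, poles only at $\cP$, no residues, and no $\fA$-periods. We will not need the recursion formula itself.

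The \emph{standard} choice of key points is
\[
\Pst=\{q\in\Sigma : r_q>|s_q|\}.
\]
Suppose that the zeros of $dx$ are simple and that $dy$ is regular and non-zero there. Then $\Pst$ consists of these zeros and of the vital points, where $(r_q,s_q)=(1,0)$, and Gen-TR is Log-TR. If the vital points are absent, or are left out of $\cP$, Gen-TR is the original recursion \cite{ABDKS-Gen}.

\subsection{Curves and operators}
Let $X$ stand for $x$ or $e^x$, and let $Y$ stand for $y$ or $e^y$. Accordingly, we call each variable \emph{additive} or \emph{exponential}. We assume that $X$ and $Y$ are meromorphic on $\Sigma$ and generate its function field, and we write $H(X,Y)=0$ for the irreducible equation between them. Rescaling $x$ and $y$ amounts to rescaling $\hbar$, so $e^{cx}$ and $e^{c'y}$ are covered as well.

The poles of $dx$ and $dy$ are the \emph{points at infinity}, and all other points are \emph{finite}. The curve is \emph{immersed} if $dx$ and $dy$ have no common zero.

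Put $R=\C[[\hbar]]$, $\hat x=x$ and $\hat y=\hbar\partial_x$. Let $\cA$ be the algebra of \emph{finite} sums $\sum c_{ab}\hat X^a\hat Y^b$ with $c_{ab}\in R$. Negative exponents are allowed for exponential variables.

\begin{definition}
A \emph{quantum curve} for $\psi$ is an operator $\hat P\in\cA$ such that $\hat P\psi=0$ and the classical limit $\hat P|_{\hbar=0}$ is non-zero.
\end{definition}

The finiteness of the sum is the essential requirement. The coefficients have to be allowed to be infinite series in $\hbar$: already for a nodal cubic they involve the formal solution of the first Painlev\'e equation \cite{IS}.

\subsection{Wave functions}
A \emph{base divisor} is a sum $D=\sum_j\alpha_jp_j$ with $\alpha_j\in\C$ and $\sum_j\alpha_j=1$, where the $p_j$ are points of the universal cover $\tilde\Sigma$ that do not lie over $\cP$. Its projection to $\Sigma$, also denoted by $D$, is required to have integer weights at finite points. Put $\int_D^z=\sum_j\alpha_j\int_{p_j}^z$. For a linear combination $\Gamma$ of integrals, put
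\[
\cZ(\Gamma)=\exp\sum_{\substack{n\ge1\\2g-2+n>0}}\frac{\hbar^{2g-2+n}}{n!}\,\Gamma^{\otimes n}\omega_{g,n}.
\]

\begin{definition}
For $\mu,w\in R^\fg$, the \emph{wave function} is $\Psi=e^{\frac1\hbar\int^z y\,dx}\,\phi/\sqrt{dx}$, where $\phi$ is the half-differential
\begin{equation}\label{eq:phi}
\phi(z)=\prod_j\cE(z,p_j)^{-\alpha_j}\sum_{k\in\mu+\Z^\fg}
e^{\pi i\,k\cdot\tau k+2\pi i\,k\cdot(w+\int_D^zv)}\,
\cZ\Big(\int_D^z+\,k\cdot\oint_{\fB}\Big).
\end{equation}
\end{definition}

The sum converges locally uniformly at each order in $\hbar$, and its leading term is a theta function with characteristic $\mu$.

For $\fg=0$ there is no sum. If moreover $D=z_0$, then $(x-x(z_0))\Psi$ is the wave function of \cite{HS} up to a constant factor. When $z_0$ is a pole of $dx$, its regularized version is $\Psi$. For $\fg>0$, formula \eqref{eq:phi} gives the non-perturbative wave function of \cite{EM,BE12}. As in \cite{ABDKS-NP,GZ}, the argument $w$ of the theta function is an independent parameter. It absorbs the second characteristic and the term $\frac1{2\pi i\hbar}\oint_\fB y\,dx$.

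The half-differential $\phi$ has constant multipliers. Indeed, the transformation law of $\cE$ and a shift of $k$ show that continuation along $\fA_j$ and $\fB_j$ multiplies $\phi$ by $e^{2\pi i\mu_j}$ and $e^{-2\pi iw_j}$ respectively, times constants independent of $\mu$, $w$ and $\hbar$.

We let operators act directly on $\phi$. With $\nabla_x=\sqrt{dx}\circ\partial_x\circ\frac1{\sqrt{dx}}$, they become
\begin{equation}\label{eq:ops}
\hat x=x,\qquad \hat y=y+\hbar\nabla_x,\qquad
e^{b\hat y}=e^{by}\exp\Big(\sum_{k\ge1}\frac{b^{k+1}\hbar^k}{(k+1)!}\partial_x^ky\Big)e^{b\hbar\nabla_x}.
\end{equation}
Thus an element of $\cA$ acts as a series in $\hbar$ of differential operators with meromorphic coefficients on $\Sigma$.

\subsection{Quantum curves from topological recursion}
For meromorphic $x$ and $y$, Bouchard and Eynard \cite{BE17} treated a class of genus zero curves whose Newton polygon has no interior points. In higher genus, the results of \cite{Iwa,MO,EG} were extended in \cite{EGMO} to generic curves with simple ramification away from the poles. The resulting operators have apparent singularities.

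For exponential variables and for Gen-TR, the results known to us concern particular families. These include the curves with an explicit dual side \cite{Wel,HS}, torus knots \cite{HS-torus}, and the figure eight knot \cite{HS-41}.

Guo and Zhang \cite{GZ} conjectured that in positive genus there is a zero $w_*$ of the closed non-perturbative partition function at which $\Psi$ is annihilated by the Weyl quantization of $H$ with corrected coefficients. They proved this for Weierstrass curves and for mirror curves of local toric weak del Pezzo surfaces, all of genus one. For higher genus they left open which conditions should select $w_*$.

\subsection{Universal $x$-$y$ duality}
The formal Laplace transform $\int e^{-xy/\hbar}\Psi\,dx$, evaluated as a Gaussian integral at its critical point, is a constant times $e^{-\frac1\hbar\int x\,dy}\,\cF\phi/\sqrt{dy}$. Here
\begin{equation}\label{eq:F}
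\cF\phi=\sqrt{dx}\,\bigg[e^{-\frac{\hbar}{2\partial_xy}\partial_\xi^2}
\exp\Big(\frac1\hbar\sum_{j\ge3}\frac{\xi^j}{j!}\partial_x^{j-1}y\Big)
\sum_{j\ge0}\frac{\xi^j}{j!}\partial_x^j\frac{\phi}{\sqrt{dx}}\bigg]_{\xi=0}.
\end{equation}
So $\cF=1+\sum_{k\ge1}\hbar^k\cF_k$, where the $\cF_k$ are differential operators with meromorphic coefficients on $\Sigma$. In particular $\cF$ is invertible.

Integration by parts, differentiation in a parameter, and translation by $O(\hbar)$ are valid for formal Gaussian integrals. They give
\begin{equation}\label{eq:swap}
\cF\hat y\cF^{-1}=y,\qquad \cF\hat x\cF^{-1}=x-\hbar\nabla_y,
\end{equation}
and the corresponding identities for the exponentials. Hence conjugation by $\cF$ turns \eqref{eq:ops} into the same formulas with $x\leftrightarrow y$ and $\hbar\to-\hbar$. We call this the \emph{swap}.

At a point $q$, the operator $\partial_x$ lowers the order of vanishing by at most $r_q$, and $\partial_xy$ has order $s_q-r_q$. Counting orders in \eqref{eq:F} gives:
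\begin{equation}\label{eq:Ford}
\cF_k\text{ lowers the order of vanishing at $q$ by at most }k(r_q+s_q).
\end{equation}

Define the extended half-differentials
\[
\Omega_n(z^+,z^-)=\frac{\prod_{i<j}\cE(z_i^+,z_j^+)\,\cE(z_j^-,z_i^-)}{\prod_{i,j}\cE(z_i^+,z_j^-)}\;
\cZ\Big(\sum_{i=1}^n\int_{z_i^-}^{z_i^+}\Big).
\]
Define $\Omega_n^\vee$ in the same way from Gen-TR with input $(\Sigma,dy,dx,B,\cP^\vee)$, where $\cP^\vee$ is the set of special points outside $\cP$. Let $\bar\cF$ be $\cF$ with $\hbar$ replaced by $-\hbar$.

\begin{theorem}[\cite{ABDKS-Gen,ABDKS-KP}]\label{thm:dual}
For every $n\ge1$,
\begin{equation}\label{eq:dual}
\Big(\prod_{i=1}^n\cF_{z_i^+}\bar\cF_{z_i^-}\Big)\Omega_n(z^+,z^-)=(-1)^n\,\Omega^\vee_n(z^-,z^+).
\end{equation}
\end{theorem}

This combines two statements. By \cite[Section 3]{ABDKS-Gen}, the two systems of differentials are related by the universal $x$-$y$ swap formula. By \cite[Section 4]{ABDKS-KP}, for any system of differentials, that formula is the Gaussian integral transform \eqref{eq:dual}. The latter paper uses $\omega_{0,1}=-y\,dx$, which changes the sign of $\hbar$. The connected and disconnected versions of \eqref{eq:dual} are equivalent, because the transform acts on each pair $z_i^\pm$ separately. The case $n=1$ is the duality of kernels used in \cite{HS}.

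\section{Quantum curves from local duality}\label{sec:main}

We use the duality only through Lemma~\ref{lem:reg}. After that, the existence proof is a dimension count of the kind familiar from Bernstein's theory of holonomic modules \cite{Ber} and Krichever's theory of Baker--Akhiezer functions \cite{Kri}. The view of a quantum curve as a deformed line bundle on $\Sigma$ also appears in \cite{DHS,KS}.

\subsection{The wave function at a key point}

\begin{lemma}\label{lem:reg}
Every coefficient of $\cF\phi$ is holomorphic at every $q\in\cP$.
\end{lemma}

\begin{proof}
Fix a lift of $q$ to $\tilde\Sigma$. We first prove the claim for
\[
\Phi_D(z)=\prod_j\cE(z,p_j)^{-\alpha_j}\,\cZ\Big(\int_D^z\Big),
\]
with arbitrary complex weights of sum $1$.

The stable differentials have no residues. So both sides of \eqref{eq:dual} continue meromorphically to $\tilde\Sigma^{2n}$ at each order in $\hbar$, and the identity holds there. Put $z=z_1^+$. Since $q\notin\cP^\vee$, the right hand side has no pole along $\{z=q\}$. Apply $\cF^{-1}$ and $\bar\cF^{-1}$ in all variables other than $z$. This creates no pole along $\{z=q\}$, so $\cF_z\Omega_n$ has none.

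Up to prime forms that do not involve $z$, we have $\Omega_n=\Phi_D(z)$ with $D=\sum_iz_i^--\sum_{i\ge2}z_i^+$. Hence the principal part of $\cF\Phi_D$ at $q$ vanishes for generic $D$ of this form. This principal part depends holomorphically on the points of $D$ as long as they avoid $\cP$. It therefore vanishes also when these points collide, which proves the claim for all integer weights.

Now fix the points $p_j$. The factor $\prod_j\cE(z,p_j)^{-\alpha_j}$ is holomorphic and invertible near $q$. After division by it, each coefficient of $\cF\Phi_D$ is a polynomial in the $\alpha_j$. Its principal part vanishes at all integer points of the hyperplane $\sum\alpha_j=1$, and so it vanishes identically.

Finally, let $\mu,w\in\C^\fg$ and fix a point $p$ not over $\cP$. The ratio $\cE(z,\fB_jp)/\cE(z,p)$ is a constant times $e^{2\pi i\int^zv_j}$. Hence the $k$-th term of \eqref{eq:phi} is a constant multiple of $\Phi_{D_k}$, where $D_k=D+\sum_jk_j(p-\fB_jp)$. At each order in $\hbar$, the sum over $k$ converges locally uniformly on a punctured disc around $q$. So $\cF$ can be applied termwise, and the sum is holomorphic on the whole disc. The case $\mu,w\in R^\fg$ follows by Taylor expansion in $\mu$ and $w$.
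\end{proof}

\subsection{The filtration by pole order}
Assume $\phi\ne0$. After division by a power of $\hbar$, its leading term $\phi_0$ is non-zero. Let
\[
V=\C(\Sigma)[[\hbar]]\cdot\phi .
\]
Since $\phi$ has constant multipliers, $V$ is stable under $\cA$ and $\cF$.

Let $\zeta$ be a local coordinate at $q$. For $f\in V$ we write $f\in\Lambda_q(\alpha)$ if all coefficients of
\[
\zeta^\alpha f\quad(\text{when } q\notin\cP),\qquad\text{or of}\qquad \zeta^\alpha\,\cF f\quad(\text{when } q\in\cP),
\]
are holomorphic at $q$. For a complex divisor $D'$ with $D'-D$ integral, put
\[
V(D')=\{f\in V: f\in\Lambda_q(D'(q))\text{ for all }q\in\Sigma\}.
\]
By \eqref{eq:phi} and Lemma~\ref{lem:reg}, we have $\phi\in V(D)$. Since $\cF\equiv1$ modulo $\hbar$, the divisor $Z=\Div\phi_0+D$ is integral and effective. The residue theorem for $d\log(\phi_0^2/dx)$ gives $\deg Z=\fg$.

\begin{lemma}\label{lem:rank}
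The map $f\mapsto(f/\phi)|_{\hbar=0}$ embeds $V(D')/\hbar V(D')$ into $H^0(\Sigma,Z+D'-D)$. Any lift of a basis of the image is an $R$-basis of $V(D')$. In particular, $V(D')$ is free of rank at most $h^0(Z+D'-D)$.
\end{lemma}

\begin{proof}
As $\cF\equiv1$ modulo $\hbar$, the leading term $f_0$ of $f\in V(D')$ satisfies $\Div f_0+D'\ge0$. If $f_0=0$, then $f/\hbar\in V(D')$. This gives the embedding. Expansion order by order in $\hbar$ shows that a lifted basis spans $V(D')$. A non-trivial relation among its elements, divided by the largest possible power of $\hbar$, would give a relation modulo $\hbar$.
\end{proof}

The following condition governs the action of $\cA$ on this filtration.

\begin{definition}
The set $\cP$ is \emph{compatible} with $(X,Y)$ if both of the following hold:
\begin{itemize}
\item if $Y=e^y$, then every $q\notin\cP$ has $r_q\le0$ or $r_q=1\le s_q$;
\item if $X=e^x$, then every $q\in\cP$ has $s_q\le0$ or $s_q=1\le r_q$.
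\end{itemize}
\end{definition}

Call $q$ \emph{plain} if either $q\notin\cP$ and $r_q=1\le s_q$, or $q\in\cP$ and $s_q=1\le r_q$. Plain points are finite, and all but finitely many points are plain. Let $D_X$ and $D_Y$ be the polar divisors of $X$ and $Y$, modified at the points that are not plain as follows:
\begin{align*}
D_Y(q)&=\max(0,-s_q,r_q)&&\text{if }Y=y\text{ and }q\notin\cP,\\
D_X(q)&=\max(0,-r_q,s_q)&&\text{if }X=x\text{ and }q\in\cP.
\end{align*}

\begin{lemma}\label{lem:shift}
Let $\cP$ be compatible.
\begin{enumerate}
\item If $q$ is plain, then $\cA$ preserves $\Lambda_q(0)$.
\item If $q$ is not plain, then $\hat Y\Lambda_q(\alpha)\subset\Lambda_q(\alpha+D_Y(q))$. If $Y$ is exponential, then moreover $\hat Y^{\pm1}\Lambda_q(\alpha)\subset\Lambda_q(\alpha\mp\ord_qY)$. The same statements hold for $X$.
\end{enumerate}
For an immersed curve, $\Pst$ is compatible. For this choice the plain points are exactly the finite points, and $D_X$, $D_Y$ are the polar divisors.
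\end{lemma}

\begin{proof}
By the swap, it suffices to prove (1) and (2) for $q\notin\cP$. There $\hat X$ is a multiplication operator, so only $\hat Y$ needs attention. We use \eqref{eq:ops}.

If $q$ is plain, then $x$ is a local coordinate and $y$ is holomorphic. This gives (1). Suppose that $q$ is not plain. If $Y=y$, the claim follows because $\nabla_x$ raises the pole order by at most $r_q$. If $Y=e^y$, then $s_q\ge0$, and $r_q\le0$ by compatibility. So $\nabla_x$ does not raise pole orders, and all $\partial_x^ky$ with $k\ge1$ are holomorphic. This gives (2).

Now let the curve be immersed and $\cP=\Pst$. A finite point has $\min(r_q,s_q)=1$, so it is plain. A key point at infinity has $s_q\le0$. A non-key point at infinity has $r_q\le0$ or $0<r_q\le-s_q$, and the second case occurs only for $Y=y$. The last assertions of the lemma follow.
\end{proof}

\subsection{Existence of the quantum curve}

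\begin{theorem}\label{thm:main}
Let the genus, the key points, the base divisor, and the parameters $\mu,w$ be arbitrary, with $\Psi\ne0$. Let $\psi=f(X)\Psi$, where $f$ is any non-zero polynomial. Then $\psi$ has a quantum curve if and only if $\cP$ is compatible with $(X,Y)$.

In that case there is a quantum curve of order at most $\deg D_X$ in $\hat Y$. The classical limit of every quantum curve is divisible by $H$.
\end{theorem}

\begin{proof}
The last assertion is the leading order of the equation $\hat P\psi=0$.

\emph{Sufficiency.} At plain non-key points, $\phi$ has finitely many poles, all of integer order. Choose a non-zero polynomial $f_1$ such that $f_1(X)$ cancels them, and put $\phi'=f_1(X)f(X)\phi$. By Lemma~\ref{lem:shift}, $\phi'\in V(D')$ for some $D'$ that vanishes at all plain points.

Put $\delta=\deg D_X$. By the same lemma, the $(N+1)(\delta+1)$ elements
\[
\hat X^a\hat Y^b\phi',\qquad 0\le a\le N,\quad 0\le b\le\delta,
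\]
lie in $V(D'+ND_X+\delta D_Y)$. By Lemma~\ref{lem:rank}, this module has rank at most $N\delta+O(1)$ as $N\to\infty$. So for large $N$ the elements are linearly dependent over $R$. Dividing a relation by a power of $\hbar$, we obtain $\hat P_1$ with $\hat P_1\phi'=0$ and non-zero classical limit. Then $\hat P_1f_1(\hat X)$ is a quantum curve for $\psi$.

\emph{Necessity.} Suppose that compatibility fails at $q$ and that $\psi$ has a quantum curve. By the swap we may assume that $q\notin\cP$ and $Y=e^y$. Put $r=r_q$. Then either $r\ge1$ and $s_q=0$, or $r\ge2$ and $s_q\ge1$.

Choose $\zeta$ so that $t:=x-x(q)=\zeta^r$. Put $h=\phi/\sqrt{dx}$, which lies in $\zeta^\beta\C[[\zeta,\hbar]]$ for some $\beta\in\C$, and put $T_b=e^{b\hbar\partial_t}$. The quantum curve gives a relation
\begin{equation}\label{eq:rel}
\sum_{b=0}^Mp_b\,Y^b\exp\Big(\sum_{k\ge1}\frac{b^{k+1}\hbar^k}{(k+1)!}\partial_t^ky\Big)T_bh=0,
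\end{equation}
with $p_b\in\C[[t,\hbar]]$ not all zero. Substitute $\hbar=ut$ and expand in powers of $\zeta$. The coefficients of $p_b$ and $h$ are then polynomials in $u$, and
\begin{equation}\label{eq:T}
T_b\big(t^\lambda c(u)\big)=t^\lambda(1+bu)^\lambda\,c\Big(\frac u{1+bu}\Big).
\end{equation}

In both cases we will derive a relation between germs at $u=0$ of the form
\begin{equation}\label{eq:imp}
\sum_{b\in J}c_b(u)\,(1+bu)^{\lambda+\kappa(b+1/u)}=0.
\end{equation}
Here $\emptyset\ne J\subset\{0,\dots,M\}$, the $c_b$ are non-zero rational functions, and either $\kappa\ne0$ or $\lambda\notin\Z$. Such a relation is impossible. This is clear for $J=\{0\}$. Otherwise the term with the largest $b$ is branched at $u=-1/b$, while all other terms are meromorphic in a disc around $0$ that contains this point.

Let $s_q=0$. Then $y-\kappa\log t$ is holomorphic in $\zeta$ for some $\kappa\ne0$. The exponential in \eqref{eq:rel} equals
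\[
e^{-\kappa b}(1+bu)^{\kappa(b+1/u)}\,(1+O(\zeta)).
\]
By \eqref{eq:T}, the lowest power of $\zeta$ occurring among the terms of \eqref{eq:rel} gives \eqref{eq:imp}.

Let $r\ge2$ and $s_q\ge1$. Put $S=\int_0^t(y-y(q))\,dt$, which is $O(\zeta^{r+1})$, and put $G=e^{S/\hbar}h\in\zeta^\beta\C[u^{\pm1}][[\zeta]]$. Multiplied by $e^{S/\hbar}$, relation \eqref{eq:rel} becomes
\[
\sum_bp_b\,Y(q)^b\,T_bG=0 .
\]
Split $G$ into components according to the exponent of $t$ modulo $\Z$. Each component satisfies this equation. If some non-zero component has non-integer exponents, its lowest term gives \eqref{eq:imp} with $\kappa=0$ and $\lambda\notin\Z$.

Otherwise $G$ is invariant under $\sigma\colon\zeta\mapsto e^{2\pi i/r}\zeta$. The Wronskian of $G$ and $\sigma G$ then vanishes, which means that
\[
(y-\sigma y)\,h\,\sigma h=\hbar\,\big(h\,\partial_t\sigma h-\sigma h\,\partial_th\big).
\]
At $\hbar=0$ we get $\sigma y=y$. So $(X,Y)$ is $r$-to-one near $q$, although $X$ and $Y$ generate the function field. This is a contradiction.
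\end{proof}

\begin{corollary}\label{cor:cases}
If $X=x$ and $Y=y$, Gen-TR has a quantum curve for every choice of key points. If $X=e^x$ and $Y=e^y$, it has one if and only if the curve is immersed and $\cP=\Pst$.
\end{corollary}

\begin{proof}
In the first case compatibility is an empty condition. In the second case $r_q,s_q\ge0$ everywhere. Compatibility excludes points with $r_q,s_q\ge2$, forces $q\in\cP$ if $r_q>s_q$, and forces $q\notin\cP$ if $r_q<s_q$. The converse is part of Lemma~\ref{lem:shift}.
\end{proof}

In particular, if a curve in $(\C^*)^2$ has a vital point, the wave function of the original recursion has no quantum curve at all. This accounts for the failures at special framings discussed in \cite{BS,GS,HS}.

\begin{remark}
For fixed $\mu$, the coefficients of $\hat P$ can be chosen to be series in $\hbar$ of entire functions of $w$. Indeed, let $\chi_1,\chi_2,\dots$ be the elements $\hat X^a\hat Y^b\phi'$ used in the proof. The number of these elements can be chosen independently of $w$, and $\det\chi_i(z_j)$ vanishes identically in $w$ and the $z_j$. Take a minimal subfamily with this property, fix all $z_j$ but one generically, and expand the determinant along the remaining row.
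\end{remark}

\begin{proposition}\label{prop:order}
Let the curve be immersed and $\cP=\Pst$. Put $d=\deg X$ and $e=\deg Y$, and write $H$ as a polynomial of degree $e$ in $X$ and $d$ in $Y$. In each of the following cases, $\psi$ has a quantum curve of the minimal possible order $d$, with classical limit $Q(X)H(X,Y)$.
\begin{enumerate}
\item $D$ is supported at infinity and $\psi=\Psi$. Then $\deg Q\le(d-1)(e-1)$.
\item $D=z_0$ is a finite point and $\psi=(X-X(z_0))\Psi$. Then $\deg Q\le(d-1)e$.
\end{enumerate}
\end{proposition}

\begin{proof}
Repeat the count with $\delta=d$ and $f_1=1$. We can take $D'=D$ in case (1) and $D'=D_X$ in case (2). Since $\fg\le(d-1)(e-1)$, the divisors in Lemma~\ref{lem:rank} have degree greater than $2\fg-2$. By Riemann--Roch, the rank is at most $Nd+de+1$ in case (1) and at most $Nd+de+d$ in case (2). These numbers are smaller than $(N+1)(d+1)$ for $N=de-d+1$ and $N=de$, respectively. The classical limit is a non-zero multiple of $H$ of degree at most $N$ in $X$ and at most $d$ in $Y$.
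\end{proof}

\subsection{The canonical quantum curve}
We now remove the factor $Q$. Let $\Delta$ be the smallest convex polygon that contains the support of $H$ and is stable under setting the exponent of an additive variable to zero. Assume that $\Delta$ is two-dimensional. Its toric surface $T_\Delta$ compactifies the ambient surface $\C^2$, $\C\times\C^*$ or $(\C^*)^2$.

Throughout this subsection we assume that $\cP=\Pst$ and that \emph{the closure of the curve in $T_\Delta$ is smooth}. The closure is then $\Sigma$, and the curve is immersed. We use the following standard facts, see \cite{Kho}.

\begin{itemize}
\item A vertex joining two edges at infinity lies in the support of $H$. So a point $p$ at infinity lies on exactly one divisor at infinity. Let $(m,n)$ be the primitive inner normal of its edge, let $N=-\min_{(a,b)\in\Delta}(am+bn)$, and let $e_p$ be the intersection multiplicity. Then $\ord_pX=e_pm$, except that only $\ord_pX\ge0$ holds when $X=x$ and $m=0$. The same applies to $Y$ and $n$. Put $D_\Delta=\sum_pe_pN\,p$.
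\item Since $H^1(T_\Delta,\mathcal O)=0$, the polynomials supported in $\Delta$ map onto $H^0(\Sigma,D_\Delta)$, with kernel $\C H$.
\item The form $\eta=dx/\partial_yH=-dy/\partial_xH$ has no zeros or poles at finite points. Let $\epsilon_X$ be $1$ if $X$ is additive and $0$ otherwise, and define $\epsilon_Y$ in the same way. There are exactly $\fg$ monomials $H_i=X^aY^b$ with $(a+\epsilon_X,b+\epsilon_Y)$ in the interior of $\Delta$. The forms $H_i\eta$ are a basis of the holomorphic differentials.
\end{itemize}

We write $\hat H$ and $\hat H_i$ for the Weyl quantizations. Thus $e^{ax+by}$ becomes $e^{a\hat x+b\hat y}$, and powers of additive variables are obtained by differentiating in $a$ and $b$.

Let $D_*$ be a complex divisor of degree $1-\fg$ supported at non-key points at infinity. Let $E$ be an effective divisor of degree $\fg$ with $h^0(E)=1$ that contains no key points. Take $D=D_*+E$ as the base divisor. By Riemann's theorem \cite{Fay}, we can fix $w^0\in\C^\fg$ such that $\theta(w^0+\int_D^zv)$ has zero divisor $E$.

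\begin{theorem}\label{thm:can}
Let $\mu\in R^\fg$.
\begin{enumerate}
\item There is a unique $w_*\in w^0-\tau\mu+\hbar R^\fg$ for which $\phi\in V(D_*)$.
\item For $w=w_*$, the wave function $\Psi$ has a quantum curve supported in $\Delta$ with classical limit exactly $H$. It is unique up to a factor in $1+\hbar R$.
\item Suppose that $e_p=1$ for all points at infinity, and that $D_*=-\frac12\Div\eta$. Then
\[
\Big(\hat H+\sum_{i=1}^\fg c_i\hat H_i\Big)\Psi=0
\]
for unique $c_i\in\hbar R$. The map $\mu\mapsto(c_1,\dots,c_\fg)$ is a bijection from $R^\fg$ to $\hbar R^\fg$.
\end{enumerate}
\end{theorem}

The choice of $D_*$ in (3) requires that $\eta$ have order zero at the key points at infinity. This is automatic when $dx$ has a pole at every point at infinity. In $(\C^*)^2$, that is the case for a generic framing.

\begin{proof}
(1) The condition $\phi\in V(D_*)$ says that, at each point $p$ of $E$, the first $E(p)$ Taylor coefficients of $\zeta^{D(p)}\phi$ vanish. These are $\fg$ equations for $w$.

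At $\hbar=0$ they say that $\theta(w+\tau\mu+\int_D^zv)$ vanishes on $E$, which holds for $w+\tau\mu=w^0$. Since $h^0(E)=1$, the Abel map is a local isomorphism at $E$. So the zero divisor of this theta function gives a local isomorphism from $w$-space to $\operatorname{Sym}^\fg\Sigma$. By Weierstrass preparation, the Taylor coefficients in question differ from local coordinates on $\operatorname{Sym}^\fg\Sigma$, centred at $E$, by an invertible triangular matrix. Hence the Jacobian of the equations is invertible, and the formal implicit function theorem gives $w_*$.

(2) Now $Z=E$. By Lemma~\ref{lem:rank}, $V(D_*+D_\Delta)$ has rank at most
\[
h^0(D_\Delta)=|\Delta\cap\Z^2|-1 .
\]
By Lemma~\ref{lem:shift}, the operator $\hat X^a\hat Y^b$ with $(a,b)\in\Delta$ raises the pole order at a point $p$ at infinity by at most $-e_p(am+bn)\le e_pN$. It preserves $\Lambda_q(0)$ at finite points. So all the elements $\hat X^a\hat Y^b\phi$ lie in $V(D_*+D_\Delta)$, and they are linearly dependent. The classical limit of any relation lies in $\C H$. Therefore the relations form a free module of rank one, generated by a relation with classical limit $H$.

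(3) We claim that
\begin{equation}\label{eq:claim}
\hat H\phi,\ \hat H_1\phi,\ \dots,\ \hat H_\fg\phi\ \in\ V(D_*+\Div\eta).
\end{equation}
Assume this for the moment. The $H_i$ form a basis of $H^0(\Sigma,\Div\eta)$, so the $\hat H_i\phi$ form a basis of this module by Lemma~\ref{lem:rank}. Since $\hat H\phi\equiv0$ modulo $\hbar$, we obtain the required $c_i$.

At finite points, \eqref{eq:claim} is Lemma~\ref{lem:shift}(1). Let $p$ be a point at infinity. If $dx$ has no pole at $p$, then $dy$ has one, and either $p\in\cP$ or $r_p+s_p\le0$. In the latter case $\cF^{\pm1}$ preserves each $\Lambda_p(\alpha)$, by \eqref{eq:Ford}. So in both cases we can apply the swap, which respects Weyl ordering. We may thus assume that $dx$ has a pole at $p$, that is, $m\ne0$.

Put $\nu=-\epsilon_Xm-\epsilon_Yn\ge0$. Along the divisor through $p$, the form $dx\wedge dy$ has a pole of order $1+\nu$, and $H$ has a pole of order $N$. Up to sign, $\eta$ is the residue of $dx\wedge dy/H$. By transversality,
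\[
\ord_p\eta=N-1-\nu .
\]

The operator $\nabla_x$ lowers pole orders at $p$ by at least $-\epsilon_Xm$. It follows from \eqref{eq:ops} that the coefficient of $\hbar^k$ in the Weyl quantization of $X^aY^b$ raises the pole order by at most
\begin{equation}\label{eq:weight}
-(am+bn)-k\nu .
\end{equation}
Indeed, this estimate is stable under products, and it holds for $\hat x$, $\hat y$, $e^{c\hat x}$ and $e^{c\hat y}$, whichever of these occur. For the monomials $H_i$ we have $-(am+bn)\le N-1-\nu$. This proves \eqref{eq:claim} for them.

For $\hat H$, the terms of order $\hbar^0$ and $\hbar^1$ are given by the transport equation
\begin{equation}\label{eq:transport}
\hat H(h\sqrt\eta)=\hbar\,\frac{dh}{\eta}\,\sqrt\eta+O(\hbar^2).
\end{equation}
Near $p$ we have $\phi=h\sqrt\eta$, where $h$ has holomorphic coefficients. So these two terms satisfy the bound in \eqref{eq:claim}. If $\nu\ge1$, the remaining terms satisfy it too, by \eqref{eq:weight} and the inequality $N-2\nu\le N-1-\nu$.

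Let $\nu=0$. Then $X=e^x$, and only monomials on the edge $am+bn=-N$ can violate the bound. Choose $\zeta$ with $x=m\log\zeta+\mathrm{const}$. Then $\phi/\sqrt{dx}=\zeta^{N/2}(c(\hbar)+O(\zeta))$. We compute the action of an edge monomial on this leading term.
\begin{itemize}
\item If $Y=e^y$, then $\partial_xy=n/m+O(\zeta)$. The operator $e^{a\hat x+b\hat y}=e^{ab\hbar/2}\hat X^a\hat Y^b$ multiplies the leading term by
\[
X^aY^b\exp\Big(\frac{b\hbar}{2m}(am+bn+N)\Big)=X^aY^b .
\]
\item If $Y=y$, then $n=0$, and the quantized monomial is $X^a(\hat y+a\hbar/2)^b$. The operator $\hat y$ multiplies the leading term by $y(p)+\hbar N/(2m)=y(p)-a\hbar/2$. So the monomial multiplies it by $X^ay(p)^b$.
\end{itemize}
In both cases the monomials act on the leading term as they do classically. These contributions cancel because $H$ vanishes on $\Sigma$. This proves \eqref{eq:claim}.

It remains to prove bijectivity. Let $\mu'=\mu+\hbar^k\gamma+O(\hbar^{k+1})$ with $\gamma\in\C^\fg$, and let $\phi'$ and $c'$ correspond to $\mu'$. If $k=0$, the leading terms satisfy $\phi_0'=e^F\phi_0$ with $dF=2\pi i\,\gamma\cdot v$. If $k\ge1$, then $\phi'=(1+\hbar^kF+O(\hbar^{k+1}))\phi$, and the multipliers show that $dF$ has $\fA$-periods $2\pi i\gamma$.

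In both cases, comparison of the two quantum curves by means of \eqref{eq:transport} gives
\[
c'-c=\hbar^{k+1}\ell+O(\hbar^{k+2}),\qquad \sum_i\ell_iH_i\eta=-dF .
\]
Hence $dF$ is holomorphic and equals $2\pi i\,\gamma\cdot v$. So $\gamma\mapsto\ell$ is a fixed linear isomorphism, and bijectivity follows order by order in $\hbar$.
\end{proof}

\begin{remark}
Let $b$ be a pole of $dx$ that is not a Weierstrass point. Take $D_*=(1-\fg)b$ and $E=\fg\,b$. Then $D=b$, and $\Psi$ is the wave function of \cite{GZ} up to a constant factor.

The first of the $\fg$ equations for $w_*$ says that $\phi$ has no pole at $b$. This is the vanishing of the closed non-perturbative partition function. The other $\fg-1$ equations supply the conditions left open in \cite{GZ}. With these conditions, part (2) proves \cite[Conjecture 1]{GZ} in every genus for the curves of this subsection. At a Weierstrass point one uses a different $E$, and hence a base divisor in place of a base point.

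The expectation in \cite{GZ} that $\fg$ corrections suffice is realized by the divisor in part (3). For $\fg=1$ and holomorphic $\eta$, the two choices of $D_*$ agree. We do not address the conjectures of \cite{GZ} on the Nekrasov--Shatashvili free energy and on Wilson loops.
\end{remark}

\section{Examples}\label{sec:ex}

\subsection{Hyperelliptic curves}
Let $H=y^2-f(x)$, where $f$ is squarefree of degree $2\fg+1$ or $2\fg+2$. The assumptions of Theorem~\ref{thm:can}(3) hold, with $\eta=dx/(2y)$. So the wave function at $w_*$ is annihilated by
\[
\hbar^2\partial_x^2-f(x)+\sum_{i=1}^{\fg}c_i(\hbar)\,x^{i-1}.
\]
For a unique $\mu\in R^\fg$ all the $c_i$ vanish. Thus TR reconstructs the WKB solution of the Schr\"odinger equation with any squarefree polynomial potential.

\subsection{A mirror curve of genus two}
The mirror curve of $\C^3/\Z_5$ is given by
\[
H=X+Y+X^{-2}Y^{-2}+u_1X^{-1}Y^{-1}+u_2 .
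\]
Choose $u_1,u_2$ so that it is smooth. There are three points at infinity, and all are poles of $dx$. The form $\eta$ has simple zeros at the two points $p_1,p_2$ that correspond to the edges through $(-2,-2)$. For $D_*=-\frac12(p_1+p_2)$, the quantum curve is
\[
e^{\hat x}+e^{\hat y}+e^{-2\hat x-2\hat y}+(u_1+c_1)\,e^{-\hat x-\hat y}+u_2+c_2 .
\]

\subsection{Fractional residues}
For $x=\log z-y$ and $y=\frac12\log(z-1)$, the operator in \cite{HS} contains a square root, and it is asked there whether such roots can be avoided. Here $e^{2x}$ and $e^{2y}$ are rational, and the curve is immersed. By Corollary~\ref{cor:cases}, the Log-TR wave function has a quantum curve that is a polynomial in $e^{2\hat x}$ and $e^{2\hat y}$.

The same holds, with suitable exponents, for every immersed genus zero curve on which $dx$ and $dy$ have only simple poles with rational residues. Note that the proof of sufficiency does not use that $X$ and $Y$ generate the function field.

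\subsection{The $(r,s)$ curves}
Let $x=z^r$ and $y=z^{-s}$ with $0<s<r$, and take $\cP=\{0\}$ and $D=\infty$. See \cite{BCGS} for the geometry of these curves. By Lemma~\ref{lem:reg} and \eqref{eq:Ford}, the coefficients of $\cF\phi$ have at most a simple pole at $\infty$ and no other poles. So $\cF\phi$ is a constant multiple of $\sqrt{dz}$, and the Laplace transform of $\Psi$ is proportional to
\[
\tilde\Psi=z^{(s+1)/2}\exp\Big(\frac{s\,z^{r-s}}{(r-s)\hbar}\Big).
\]
On this side, $\hat y\hat x$ acts as $\frac\hbar s z\partial_z$. Hence $\hat y\hat x-\hbar\frac{s+1+2j(r-s)}{2s}$ maps $z^{j(r-s)}\tilde\Psi$ to $z^{(j+1)(r-s)}\tilde\Psi$. After $s$ steps we obtain the quantum curve
\[
\hat y^{\,r-s}\prod_{j=0}^{s-1}\Big(\hat y\hat x-\hbar\,\frac{s+1+2j(r-s)}{2s}\Big)-1 .
\]
For $s=1$ this is $\hat y^{\,r-1}\hat x\hat y-1$, as in \cite{HS}. For $s=2$ its $\hbar$-corrections differ from those printed there. As a check, for $(r,s)=(3,2)$ our operator has the solution
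\[
z^{-1}e^{3z/\hbar}\Big(1+\frac{7\hbar}{144z}+\dots\Big).
\]
This agrees with the Gen-TR values $\omega_{1,1}=d\big(\frac7{144z}\big)$ and $\omega_{0,3}=0$.

\begin{thebibliography}{99}

\bibitem{ABDKS-KP} A.~Alexandrov, B.~Bychkov, P.~Dunin-Barkowski, M.~Kazarian, S.~Shadrin, \emph{KP integrability through the $x$-$y$ swap relation}, arXiv:2309.12176.

\bibitem{ABDKS-Log} A.~Alexandrov, B.~Bychkov, P.~Dunin-Barkowski, M.~Kazarian, S.~Shadrin, \emph{Log topological recursion through the prism of $x$-$y$ swap}, arXiv:2312.16950.

\bibitem{ABDKS-Gen} A.~Alexandrov, B.~Bychkov, P.~Dunin-Barkowski, M.~Kazarian, S.~Shadrin, \emph{Degenerate and irregular topological recursion}, arXiv:2408.02608.

\bibitem{ABDKS-NP} A.~Alexandrov, B.~Bychkov, P.~Dunin-Barkowski, M.~Kazarian, S.~Shadrin, \emph{KP integrability of non-perturbative differentials}, arXiv:2412.18592.

\bibitem{Ber} I.~N.~Bernstein, \emph{The analytic continuation of generalized functions with respect to a parameter}, Funct. Anal. Appl. 6 (1972).

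\bibitem{BE12} G.~Borot, B.~Eynard, \emph{Geometry of spectral curves and all order dispersive integrable system}, SIGMA 8 (2012).

\bibitem{BCGS} V.~Bouchard, N.~K.~Chidambaram, A.~Giacchetto, S.~Shadrin, \emph{Theta classes: generalized topological recursion, integrability and $\mathcal W$-constraints}, preprint (2025).

\bibitem{BE17} V.~Bouchard, B.~Eynard, \emph{Reconstructing WKB from topological recursion}, J. \'Ec. polytech. Math. 4 (2017).

\bibitem{BS} V.~Bouchard, P.~Su{\l}kowski, \emph{Topological recursion and mirror curves}, Adv. Theor. Math. Phys. 16 (2012).

\bibitem{CEO} L.~Chekhov, B.~Eynard, N.~Orantin, \emph{Free energy topological expansion for the 2-matrix model}, JHEP 12 (2006).

\bibitem{DHS} R.~Dijkgraaf, L.~Hollands, P.~Su{\l}kowski, \emph{Quantum curves and $\mathcal D$-modules}, JHEP 11 (2009).

\bibitem{EG} B.~Eynard, E.~Garcia-Failde, \emph{From topological recursion to wave functions and PDEs quantizing hyperelliptic curves}, arXiv:1911.07795.

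\bibitem{EGMO} B.~Eynard, E.~Garcia-Failde, O.~Marchal, N.~Orantin, \emph{Quantization of classical spectral curves via topological recursion}, arXiv:2106.04339.

\bibitem{EM} B.~Eynard, M.~Mari\~no, \emph{A holomorphic and background independent partition function for matrix models and topological strings}, J. Geom. Phys. 61 (2011).

\bibitem{EO} B.~Eynard, N.~Orantin, \emph{Invariants of algebraic curves and topological expansion}, Commun. Number Theory Phys. 1 (2007).

\bibitem{Fay} J.~Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem{GS} S.~Gukov, P.~Su{\l}kowski, \emph{A-polynomial, B-model, and quantization}, JHEP 02 (2012).

\bibitem{GZ} S.~Guo, Q.~Zhang, \emph{Canonical quantum curve I}, arXiv:2611.00997.

\bibitem{HS} A.~Hock, S.~Shadrin, \emph{Quantum curves in the context of symplectic duality}, arXiv:2504.14924.

\bibitem{HS-torus} A.~Hock, S.~Shadrin, \emph{Augmentation curve for torus knots}, arXiv:2610.21585.

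\bibitem{HS-41} A.~Hock, S.~Shadrin, \emph{Colored Jones polynomial of figure eight knot and non-perturbative topological recursion}, arXiv:2611.34110.

\bibitem{Iwa} K.~Iwaki, \emph{2-parameter $\tau$-function for the first Painlev\'e equation: topological recursion and direct monodromy problem via exact WKB analysis}, Comm. Math. Phys. 377 (2020).

\bibitem{IS} K.~Iwaki, A.~Saenz, \emph{Quantum curve and the first Painlev\'e equation}, SIGMA 12 (2016).

\bibitem{Kho} A.~G.~Khovanskii, \emph{Newton polyhedra and the genus of complete intersections}, Funct. Anal. Appl. 12 (1978).

\bibitem{KS} M.~Kontsevich, Y.~Soibelman, \emph{Airy structures and symplectic geometry of topological recursion}, Proc. Sympos. Pure Math. 100 (2018).

\bibitem{Kri} I.~M.~Krichever, \emph{Methods of algebraic geometry in the theory of non-linear equations}, Russian Math. Surveys 32 (1977).

\bibitem{MO} O.~Marchal, N.~Orantin, \emph{Quantization of hyper-elliptic curves from isomonodromic systems and topological recursion}, arXiv:1911.07739.

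\bibitem{Wel} Q.~Weller, \emph{The Laplace transform and quantum curves}, arXiv:2406.17081.

\end{thebibliography}

\end{document}
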